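\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\Z}{\mathcal Z}
\newcommand{\ep}{\varepsilon}
\newtheorem{defi}{Definition}[section]
\newtheorem{prob}[defi]{Problem}
\newtheorem{rema}[defi]{Remark}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Complete Ricci flows from collapsed PIC1 manifolds, with local bounds of the form $\frac ct$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct complete Ricci flows on open PIC1 manifolds of dimension $n\ge4$, assuming neither an upper curvature bound nor a lower volume bound. We assume that the Busemann function is proper, and that on a sequence of thin shells the negative part of the sectional curvature grows at most quadratically. This proves Topping's existence conjecture for this class of manifolds. The speed of the flow is bounded by $\frac ct$ on every ball. The solution is obtained by closing up large domains to manifolds of positive isotropic curvature in dimension $n+1$, and by controlling the area of minimal discs along their Ricci flows through singularities.
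\end{abstract}

\section{Existence results for Ricci flow without volume or upper curvature bounds}

A Ricci flow starting at $(M,g_0)$, in the sense of Hamilton \cite{Ha82}, is a smooth solution of
\[
\partial_t g(t)=-2\Ric(g(t)),\quad t\in[0,T],\qquad g(0)=g_0 .
\]
Shi \cite{Shi} showed that a complete solution exists if $g_0$ is complete and has bounded curvature. Simon \cite{Si} showed that a bound $|\Rm|\le\frac ct$ is enough to keep an initially regular region regular, whatever the initial metric looks like elsewhere; see also B.-L. Chen \cite{Ch}. So in order to start the flow from a metric of unbounded curvature, it suffices to find approximate solutions which satisfy such bounds locally, on a common time interval.

Some hypothesis is needed for this: Peachey \cite{Pea} gave complete metrics with curvature operator at least $-\ep$ which start no complete flow. The natural hypothesis is that $g_0$ be weakly PIC1, which in dimension three means $\Ric\ge0$. The following problem is due to Topping, who expects a positive answer \cite{To}.

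\begin{prob}\label{prob}
Does every complete weakly PIC1 manifold admit a weakly PIC1 Ricci flow for a short time, and can the flow be taken to be complete?
\end{prob}

If unit balls have volume bounded below, the answer is yes. This is the outcome of work of Simon--Topping \cite{ST}, Bamler--Cabezas-Rivas--Wilking \cite{BCW}, Hochard \cite{Ho} and Lai \cite{La1}. It is also yes under a pinching condition \cite{LT}, which however forces an open manifold to be flat \cite{DLSST}. In dimension three, Lai \cite{La2} obtained possibly incomplete flows from singular Ricci flows; see also \cite{CM}. For collapsed manifolds of dimension $n\ge4$, the closest result is that of Cabezas-Rivas and Wilking \cite{CW}. They assume non-negative complex sectional curvature and double the members of a convex exhaustion. A PIC1 metric may have negative sectional curvatures. The level sets of its Busemann function are then known only to be two-convex, and doubling does not preserve PIC1.

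We now fix the terminology. We write $(\cdot,\cdot)$ for the complex bilinear extension of the metric, and $\Rm(z,w)=\Rm(z,w,\bar z,\bar w)$. For real orthonormal vectors this is the sectional curvature.

\begin{defi}
A metric is \emph{PIC1} if $\Rm(z,w)>0$ for all linearly independent complex vectors with $(z,z)=(z,w)=0$. It is \emph{PIC} if this holds whenever also $(w,w)=0$. The word \emph{weakly} allows equality.

A real symmetric form $S$ is \emph{two-positive} if its trace on every two-plane is positive, or equivalently if $S(z,\bar z)>0$ whenever $z\ne0$ and $(z,z)=0$. We write $\Ric_2>0$ if $\Rm(\cdot,e,\cdot,e)$ is two-positive on $e^\perp$ for all unit vectors $e$.

The \emph{Busemann function} of a complete open manifold at $p$ is
\[
b(x)=\lim_{r\to\infty}\big(r-\dist(x,\partial B(p,r))\big).
\]
We call it \emph{proper} if its sublevel sets are compact.
\end{defi}

PIC1 implies $\Ric_2>0$, and weakly PIC1 implies $\Ric_2\ge0$. The function $b$ is $1$-Lipschitz and $b(p)=0$. After scaling the metric up, which does not affect the form of the hypotheses below, we may assume
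\begin{equation}\label{norm}
|\Rm(g_0)|\le1\ \text{ on }B(p,1),\qquad \operatorname{inj}(p)\ge1 .
\end{equation}

\begin{theo}\label{main}
Let $(M^n,g_0)$, $n\ge4$, be complete, connected and non-compact. Suppose that it is PIC1, or more generally weakly PIC1 with $\Ric_2>0$ outside a compact set. Let $p$ satisfy \eqref{norm}, and assume that
\begin{itemize}
\item[(a)] the Busemann function $b$ at $p$ is proper;
\item[(b)] there are $K\ge1$ and $c_k\to\infty$ such that $\sec\ge-Kc_k^2$ on $\{|b-c_k|\le2\}$.
\end{itemize}
Then there is a complete weakly PIC1 Ricci flow $g(t)$ on $M\times[0,T]$ with $g(0)=g_0$, where $T=\ep(n)/\sqrt K$. For all $t\in(0,T]$, $x\in M$ and $\rho\ge1$,
\[
d_t(p,x)\ge b(x)-C(n),\qquad |\Rm|\le\frac{C(n,\rho)}{t}\ \text{ on }B_t(p,\rho).
\]
\end{theo}

Condition (b) is automatic if the sectional curvature is bounded below. Condition (a) is automatic for manifolds of slow growth.

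\begin{coro}
Let $(M^n,g_0)$, $n\ge4$, be a complete open PIC1 manifold with $\sec\ge-C(1+d(p,\cdot)^2)$. Suppose that $\vol B(p,r)=O(r^2)$, or that $\limsup_{r\to\infty}r^{-1}\operatorname{diam}\partial B(p,r)<1$. Then $g_0$ starts a complete weakly PIC1 Ricci flow.
\end{coro}

\begin{proof}
In both cases $\liminf_{x\to\infty} b(x)/d(p,x)>0$, which gives (a) and (b). In the first case $b/d(p,\cdot)\to1$ by \cite[Theorem 1.10]{ChMa}. In the second, $b\ge r-\operatorname{diam}\partial B(p,r)$ on $\partial B(p,r)$, since $b=r$ where a ray from $p$ meets this sphere.
\end{proof}

We do not solve Problem \ref{prob} in full. In particular, (a) can fail for PIC1 metrics \cite{Xue}.

The proof starts from the observation of Brendle and Schoen \cite{BS1} that $M$ is weakly PIC1 exactly when $M\times S^1$ is weakly PIC. Given a two-convex domain $\Omega\subset M$, we shrink the circle to a point along $\partial\Omega$. This yields a closed weakly PIC manifold with an $O(2)$ symmetry, which we evolve through singularities. We then never have to estimate a failure of the PIC1 condition. It is enough to show that the length of the circle stays almost constant, and its logarithm solves the heat equation. The fixed set of the circle action moves inwards, and we control its motion by the area of invariant minimal discs.

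The use of singular flows in an exhaustion argument comes from \cite{La2}, and the use of the distance to the boundary to obtain completeness is modelled on \cite{CW}. Further sources are given with the lemmas.

\section{Proof of the theorem by means of flows in dimension $n+1$}

We quote three results. A Ricci flow spacetime $\M$ is a manifold with a time function, a time vector field $\partial_t$, and metrics $G(t)$ on the slices $\M_t$, such that $\mathcal L_{\partial_t}G=-2\Ric_G$; see \cite{KL}. The integral curves of $\partial_t$ are called worldlines. We denote a point and its worldline by the same letter, and we write $R$ for the scalar curvature.

\begin{theo}[Ricci flow through singularities]\label{sing}
Let $(N,G_0)$ be closed and connected, of dimension $m\ge5$, with torsion-free fundamental group. Suppose that $G_0$ is weakly PIC, and PIC at some point. Then there is a connected Ricci flow spacetime $\M$ with $\M_0=(N,G_0)$ which has the following properties for every $T<\infty$.
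\begin{itemize}
\item[(1)] All slices are weakly PIC.
\item[(2)] The function $R:\M_{\le T}\to[0,\infty)$ is proper.
\item[(3)] If $x_i\in\M_{\le T}$ and $R(x_i)\to\infty$, then the slices through $x_i$, rescaled by $R(x_i)$, subconverge smoothly to a complete pointed manifold with $\sec\ge0$. If its universal cover splits off a line, that cover is a round cylinder $S^{m-1}\times\R$.
\item[(4)] The action of the isometry group of $G_0$ extends to a smooth action on $\M$ preserving $t$, $\partial_t$ and $G$.
\end{itemize}
\end{theo}

This statement is assembled from the following works. The smooth flow is immediately PIC, by the strong maximum principle of \cite{BS2}. Ricci flow with surgery for PIC metrics, with its pinching and canonical neighbourhood theorems, is due to Brendle \cite{Br} for $m\ge12$. After work of Z. Chen \cite{ZCh} and Cho \cite{Cho}, it was obtained in all dimensions by Brendle and Tsiamis \cite{BT}. The assumption on $\pi_1$ excludes non-trivial incompressible space forms. The spacetime is the limit of these flows as in Kleiner--Lott \cite{KL}; see \cite{Has} and \cite[Section 6]{Li}. Property (4) follows from its uniqueness, which is Haslhofer's extension \cite{Has} of the theorem of Bamler and Kleiner. Thus for $n\le10$ our theorem depends on these recent extensions of \cite{Br}.

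\begin{theo}[{\cite{Si}, \cite[Theorem 3.1]{Ch}}]\label{local}
In a Ricci flow of dimension $m$, let the balls $B_t(x,r)$, $t\in[0,T]$, be relatively compact. Suppose that on them $|\Rm|\le r^{-2}$ at $t=0$, and $|\Rm|\le\frac ct$ for $t>0$. Then $|\Rm|\le C(m,c)r^{-2}$ on $B_t(x,r/2)$.
\end{theo}

The proof is a maximum principle argument on the union of these balls, so it applies in a spacetime without change.

\begin{theo}[{\cite[Lemma 4.2]{BCW}}]\label{ancient}
A non-flat, complete, weakly PIC1 ancient Ricci flow with bounded curvature does not have Euclidean volume growth.
\end{theo}

Next consider a warped product $G=g+\varphi^2d\theta^2$. Put
\[
u=\log\varphi,\qquad H=-\nabla^2\varphi/\varphi=-\nabla^2u-du\otimes du,\qquad \tau=\varphi^{-1}\partial_\theta .
\]
The curvature tensor of $G$ agrees with that of $g$ on the base, its components containing exactly one $\tau$ vanish, and $\Rm_G(\cdot,\tau,\cdot,\tau)=H$. Every isotropic two-plane has a basis $z,\ w+s\tau$ with $z,w$ tangent to the base and $s^2=-(w,w)$. Hence $G$ is weakly PIC if and only if
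\begin{equation}\label{Z}
\Rm_g(z,w)+|(w,w)|\,H(z,\bar z)\ge0\quad\text{whenever }(z,z)=(z,w)=0 .
\end{equation}
Take $w=e$ to be a real unit vector, and sum over $z=e_i+\sqrt{-1}\,e_j$ for an orthonormal basis of $e^\perp$. This gives
\begin{equation}\label{W}
W(e):=\Ric_g(e,e)+\tr H-H(e,e)\ge0 .
\end{equation}
We also use the metric $\hat g=\varphi^2g$ and its distance $\hat d$. We define
\[
A(x)=\sup\{r:\text{ the $\hat g$-ball of radius $r$ about $x$ is relatively compact}\}.
\]
This function is $1$-Lipschitz for $\hat g$. In our application $2\pi A(x)$ will be the least area of a rotationally symmetric disc bounded by the circle over $x$.

Now fix a large $k$, and put
\[
c=c_k,\qquad \ell=\frac1{20\sqrt K\,c}.
\]
Let $V_k$ be the component of $\{b<c-1\}$ containing $p$. It contains $B_0(p,c-1)$. Lemma \ref{cap} below provides a closed manifold $(N^{n+1},G_0)$, satisfying the hypotheses of Theorem \ref{sing}, with an isometric action of $O(2)$. The fixed set of $SO(2)$ is non-empty. Its complement is a warped product $(U_0\times S^1,g+\varphi^2d\theta^2)$, with $O(2)$ acting on $S^1$ in the usual way. Moreover $V_k\subset U_0$, and
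\begin{equation}\label{init}
\begin{gathered}
\varphi\le\ell,\qquad (g,\varphi)=(g_0,\ell)\ \text{ on }V_k,\\
A(p)\ge\ell(c-1),\qquad A(x)\le\ell(c+2-b(x))\ \text{ for }x\in V_k .
\end{gathered}
\end{equation}

Let $\M$ be the spacetime of Theorem \ref{sing}. Let $X$ generate the action of $SO(2)$, put $\varphi=|X|$, and call $\Z=\{X=0\}$ the \emph{axis}. Remove $\Z$ from the fixed set of the reflection $\theta\mapsto-\theta$, and let $\U$ be the component which contains $U_0\times\{0\}$. Then $\U$ is a union of worldlines and is closed in $\M\setminus\Z$. Its slices $(U_t,g(t))$ are totally geodesic hypersurfaces normal to $X$. So $G=g+\varphi^2d\theta^2$ is a weakly PIC Ricci flow on $\U\times\R$, locally isometric to $\M$, and
\begin{equation}\label{flow}
\partial_tg=-2\Ric_g-2H,\qquad \partial_tu=-\tr H=\Delta_Gu .
\end{equation}
From now on, balls $B_t$, volumes and $A(x,t)$ refer to $U_t$. By Lemma \ref{axis}, $\varphi\le\ell$ at all times.

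\begin{proof}[Proof of Theorem \ref{main}]
In this proof $C$ depends only on $n$.

\emph{Step 1: control near $p$.} By \eqref{norm} there is $v=v(n)>0$ with $\vol B_0(p,\frac14)\ge4v$. Let $c_*$ be the constant of Lemma \ref{curv} for this $v$ and $\rho=1$. Let $K_*=C(n+1,c_*)\ge1$ be the constant of Theorem \ref{local}. Call a time $t$ \emph{good} if the worldline of $p$ exists up to time $t$, the closed ball $\bar B_t(p,\frac12)$ is compact, and
\[
|\Rm_G|<2K_*\ \text{ and }\ |\nabla u|<1\ \text{ on }\bar B_t(p,\tfrac12),\qquad \vol B_t(p,\tfrac12)>v .
\]
This is an open condition which holds at $t=0$. Suppose that all times in $[0,t_1)$ are good, where $t_1\le T=\ep/\sqrt K$. For these times Lemma \ref{area} gives
\begin{equation}\label{Ap}
A(p,t)\ge\ell(c-1)-2t-C\ell t .
\end{equation}
Since $2t\le40\ep\,\ell c$, the right-hand side is at least $\ell c/2$ if $\ep=\ep(n)$ is small and $k$ is large. As $\varphi\le\ell$, the balls $B_t(p,c/3)$ are relatively compact. Lemma \ref{grad} then gives
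\begin{equation}\label{du}
|\nabla u|\le C/c\quad\text{on }B_t(p,c/6).
\end{equation}
So for each $\rho\ge1$ and all sufficiently large $k$, Lemma \ref{curv} gives
\begin{equation}\label{ct}
|\Rm_G|\le C(n,\rho)/t\quad\text{on }B_t(p,\rho).
\end{equation}
With $\rho=1$, Theorem \ref{local} yields $|\Rm_G|\le K_*$ on $B_t(p,\frac12)$. If $\ep$ is small, the worldlines of $B_0(p,\frac14)$ therefore stay in this ball, and $\vol B_t(p,\frac12)\ge2v$.

By Theorem \ref{sing}(2), the worldline of $p$ extends to $t_1$. Since $A(p,\cdot)$ is continuous, \eqref{Ap} holds at $t_1$, and then so do the other estimates. Thus $t_1$ is good. It follows that \eqref{Ap}--\eqref{ct} hold on all of $[0,T]$.

\emph{Step 2: the limit.} We have $|\partial_tu|\le CK_*$ at $p$, so $\varphi(p,t)\ge\ell/2$ if $\ep$ is small. Fix $\rho_0\ge1$ and put $\rho=4(\rho_0+2)$. By \eqref{du}, $\varphi\ge\ell/4$ on $B_t(p,\rho)$ for large $k$.

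Let $x\in B_0(p,\rho_0)$. As long as $\hat d_t(p,x)\le\ell(\rho_0+1)$, there is a shortest $\hat g$-geodesic from $p$ to $x$, and it lies in $B_t(p,\rho)$. By Lemma \ref{area} and \eqref{du}, $\hat d_t(p,x)$ then increases at rate at most $C\ell/c$. Hence, for large $k$, the worldline of $x$ exists and stays in $B_t(p,\rho)$ on $[0,T]$.

By \eqref{ct}, with radius $\rho+1$, and Theorem \ref{local}, the curvature of $G$ is bounded on $B_0(p,\rho_0)\times[0,T]$ independently of $k$. Replace $\theta$ by $\ell\theta$ and $u$ by $u-\log\ell$, so that the initial metric there is $g_0+d\theta^2$. Shi's local derivative estimates for smooth initial data now give a subsequence converging in $C^\infty_{\rm loc}(M\times\R\times[0,T])$ to a weakly PIC Ricci flow $g(t)+e^{2u}d\theta^2$. By \eqref{du}, $\nabla u=0$ in the limit, and so $H=0$. By \eqref{flow} and \eqref{Z}, $g(t)$ is a weakly PIC1 Ricci flow on $M$ with $g(0)=g_0$.

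Write $g_k$ for the approximating metrics. Smooth local convergence gives
\begin{equation}\label{usc}
\limsup_{k\to\infty}d_{g_k(t)}(p,x)\le d_{g(t)}(p,x).
\end{equation}
So \eqref{ct} implies the curvature bound in the theorem.

\emph{Step 3: completeness.} Fix $x\in M$ and let $k$ be large. By Lemma \ref{area}, \eqref{init} and \eqref{du},
\[
A(x,t)\le\ell(c+2-b(x))-2t+C\ell t .
\]
We subtract this from \eqref{Ap}. The terms $\ell c$ and $2t$ cancel, and we get
\[
\ell\,d_{g_k(t)}(p,x)\ge\hat d_t(p,x)\ge A(p,t)-A(x,t)\ge\ell\,(b(x)-C).
\]
By \eqref{usc}, $d_{g(t)}(p,x)\ge b(x)-C$. Since $b$ is proper, $g(t)$-bounded sets are relatively compact. So $g(t)$ is complete.
\end{proof}

\section{Closing up a two-convex domain with positive isotropic curvature}

The first step of the next proof is a quantitative form of the argument of Wu \cite{Wu} and Shen \cite{Sh}. The second is a bending construction of the kind used for doubling manifolds with boundary. That two-convexity is the boundary condition suited to PIC is known from \cite{Chow}.

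\begin{lemm}\label{cap}
Under the hypotheses of Theorem \ref{main}, for each large $k$ there is a closed connected $O(2)$-manifold $(N^{n+1},G_0)$ of the form described in Section 2 which satisfies \eqref{init}. It is weakly PIC, it is PIC at some point, and its fundamental group is free.
\end{lemm}

\begin{proof}
Put $\Lambda=\sqrt K\,c\ge1$, so that $\ell=1/(20\Lambda)$.

\emph{Step 1: the warping function.} From every $x$ there is a ray $\gamma$ with $b(\gamma(s))=b(x)+s$, namely a limit of shortest segments to large spheres about $p$. The function $\beta=b(x)+s-d(\cdot,\gamma(s))$ is smooth near $x$ and touches $b$ from below at $x$. Its Hessian at $x$ annihilates $\gamma'$. For a parallel field $P$ of two-planes normal to $\gamma$, the second variation formula gives
\[
\tr_P\nabla^2\beta\ge-\frac2s+\int_0^s\Big(1-\frac\sigma s\Big)^2\tr_P\Rm(\cdot,\gamma',\cdot,\gamma')\,d\sigma .
\]
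The integrand is non-negative, and $\Ric_2>0$ outside a compact set. So for large $s$ the right-hand side has a positive lower bound, uniformly for $x$ in the compact set $\{b\le c+1\}$.

If $|b(x)-c|\le1$, we can also use a variation field which decays linearly over the length $1/\Lambda$. By (b), this gives $\nabla^2\beta\ge-2\Lambda$. In the same way $\nabla^2\beta\ge-2\Lambda'$ on all of $\{b\le c+1\}$, for some $\Lambda'\ge\Lambda$.

Choose a smooth function $\Xi$ with $\Xi'>0$ and $\Xi''\ge4\Lambda\Xi'$, such that $\Xi(s)=e^{4\Lambda(s-c)}$ for $s\ge c-\frac12$ and $\Xi''\ge4\Lambda'\Xi'$ for $s\le c-1$. Then on $\{b\le c+1\}$ the function $\Xi\circ b$ has lower support functions with uniformly two-positive Hessians. It is semiconvex, and its local Lipschitz constant is $\Xi'\circ b$.

Two-positivity is an open convex condition. So we can smooth $\Xi\circ b$ as in \cite{Wu}, for instance by mollifying in small charts and patching with regularised maxima. This changes the values, and increases the local Lipschitz constants, by arbitrarily small amounts. We obtain a smooth function $f$ on $\{b<c+1\}$ with two-positive Hessian such that
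\[
|f-\Xi\circ b|\le\tfrac1{100},\qquad|\nabla f|\le5\Lambda\ \text{ on }\{f\le\tfrac{11}{10}\}.
\]

Let $a\in[1,\frac{11}{10}]$ be a regular value of $f$, and let $\Omega$ be the component of $\{f\le a\}$ containing $p$. It is a compact domain in $\{b<c+\frac12\}$, and its boundary has two-positive second fundamental form. Also $f<\frac14$ on $V_k$, so $V_k\subset\Omega$. A Morse perturbation of $f$ has critical points of index at most one. Hence $\pi_1(\Omega)$ is free.

Let $\chi$ be smooth and concave, with $\chi(0)=0$, $0\le\chi'\le2$, and $\chi=1$ on $[\frac34,\infty)$. Put $\varphi_1=\ell\chi(a-f)$. Then $-\nabla^2\varphi_1$ is weakly two-positive and $|\nabla\varphi_1|\le\frac12$. Moreover $\varphi_1=\ell$ on $V_k$, and $\varphi_1$ vanishes exactly on $\partial\Omega$.

\emph{Step 2: the axis.} On a thin collar of $\partial\Omega$, disjoint from $V_k$, write $g_0=d\rho^2+h_\rho$, where $\rho$ is the distance to $\partial\Omega$. We may assume that $S=-\frac12\partial_\rho h_\rho$ is uniformly two-positive on the level sets of $\rho$. We extend $S$ by zero in the normal direction. Below we choose $L$ large, then $\sigma$ small, and then $r_0$ much smaller than $\sigma$.

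Fix a smooth concave function $q_1:[0,\infty)\to[0,1]$ which is linear near $0$, with $q_1(0)=0$, which equals $1$ on $[1,\infty)$, and which satisfies $q_1'\ge\kappa(1-q_1)$ for some $\kappa>0$. For the last property it suffices that $1-q_1(s)=e^{-1/(1-s)}$ for $s$ slightly less than $1$. Put $q(r)=q_1(r/r_0)$. On $(0,r_0]$ we have
\begin{equation}\label{q}
q'\ge\kappa(1-q)/r_0,\qquad q/r\ge\max(q',1/r_0).
\end{equation}
Define
\[
\rho(r)=\sigma+\int_0^rq,\qquad F(r)=\int_0^re^{-L(\rho(s)-\sigma)}\,ds,\qquad g=dr^2+h_{\rho(r)} .
\]
Near $r=0$ the function $\rho$ is even and $F$ is odd, with $F'(0)=1$. So $g+F^2d\theta^2$ is a smooth metric on $\partial\Omega\times D^2$. For $r\ge r_0$ we have $g=g_0$. The warping function $F$ has
\begin{equation}\label{HF}
H=\frac{qF'}F\,(S+L\,dr^2).
\end{equation}

We now check \eqref{Z} for $0<r\le r_0$. We may take $z,w$ to be Hermitian orthonormal. Let $\nu=\partial_r$, identified with $\partial_\rho$, and put
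\[
\mu=|(w,w)|,\qquad y=z_\nu w-w_\nu z .
\]
The vector $y$ is tangent to the level sets, and $|(y,y)|=\mu|z_\nu|^2$. Let $P$ multiply the normal component of a vector by $q$. The Gauss, Codazzi and Riccati equations give
\begin{align*}
\Rm_g(z,w)={}&\Rm_{g_0}(Pz,Pw)+q'S(y,\bar y)\\
&+(1-q^2)\big(S(z,\bar z)S(w,\bar w)-|S(z,\bar w)|^2\big).
\end{align*}
There are $\alpha,C>0$, depending only on the collar, such that
\begin{align*}
\Rm_{g_0}(Pz,Pw)&\ge-C(1-q)|y|,\\
S(y,\bar y)&\ge\alpha|y|^2-C\mu|z_\nu|^2,\\
S(z,\bar z)&\ge\alpha-C|z_\nu|^2,\\
S(z,\bar z)S(w,\bar w)-|S(z,\bar w)|^2&\ge\alpha-C(|y|+\mu).
\end{align*}
The first inequality holds because $g_0$ is weakly PIC1 and $Pz\wedge Pw=z\wedge w-(1-q)\,\nu\wedge y$. For the next two, write a tangential vector $\xi$ as a phase times $s_1e_1+\sqrt{-1}\,s_2e_2$, with $e_1,e_2$ orthonormal. This shows that $S(\xi,\bar\xi)\ge\alpha|\xi|^2-C|(\xi,\xi)|$, which we apply to $y$ and to the tangential part of $z$. For the last inequality, note that if $|y|=\mu=0$, then $z,w$ span a tangential isotropic plane. The Hermitian form $S$ is positive definite on such a plane, and the inequality follows by compactness.

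Take $L=3C$. If $r_0$ is small, then $F'/F\ge1/(2r)$ on $(0,r_0]$. By \eqref{q} and \eqref{HF},
\[
H(z,\bar z)\ge\frac\alpha{2r_0}+Cq'|z_\nu|^2 .
\]
So the left-hand side of \eqref{Z} is at least
\[
(1-q)\Big(\alpha-3C|y|+\frac{\alpha\kappa}{r_0}|y|^2\Big)+\mu\Big(\frac\alpha{2r_0}-2C\Big)\ \ge\ \frac\alpha2(1-q),
\]
if $r_0$ is small. Thus the metric is weakly PIC for $r\le r_0$, and PIC where $0<q<1$.

\emph{Step 3: gluing.} For $r\ge r_0$ in the collar, $-\nabla^2F$ is two-positive by \eqref{HF}. At $\rho=4\sigma$ we have $F\ge3\sigma e^{-3L\sigma}>2\sigma\ge\varphi_1$, if $\sigma$ is small. At $r=r_0$ we have $F\le r_0<\varphi_1$, if $r_0$ is small.

Let $\varphi=F$ for $r\le r_0$, let $\varphi=\varphi_1$ for $\rho\ge4\sigma$, and let $\varphi$ be a regularised minimum of $F$ and $\varphi_1$ in between. A regularised minimum is concave and non-decreasing in its arguments. So outside $\{r<r_0\}$ the form $H$ is weakly two-positive, and both terms in \eqref{Z} are non-negative.

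Put $U_0=\Omega\cap\{\rho>\sigma\}$, and let $N$ be the completion of $(U_0\times S^1,g+\varphi^2d\theta^2)$. It is diffeomorphic to $\partial(\Omega\times D^2)$, so $\pi_1(N)=\pi_1(\Omega)$.

A curve from $p$ has $g_0$-length at least $c-1$ before it leaves $V_k$. This gives the bound on $A(p)$. From $x\in V_k$, follow the ray of Step 1 until it meets $\{r=r_0\}$, and then move radially to $\{r=0\}$. This curve has length at most $c+2-b(x)$. Since $\varphi\le\ell$, the bound on $A(x)$ follows.
\end{proof}

\section{Results on the motion of the axis}

In the next two lemmas we work in $\M_{\le T}$, and constants may depend on $\M$. None of these constants enters Lemma \ref{area}. We show first that singularities occur only at the axis.

\begin{lemm}\label{axis}
We have $\varphi\le\ell$, and the sets $\{\varphi\ge\delta\}$, $\delta>0$, are compact. There is a constant $C$ such that $A(y)\le C\varphi(y)^2$ for all $y\in\U$ with $\varphi(y)$ small. For every $L$, the ball of radius $L\varphi(y)$ about $y$ in $\M_t$ is relatively compact if $\varphi(y)$ is small enough.
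\end{lemm}

\begin{proof}
The spacetime is connected, so the principal isotropy group is the same as near $\M_0$. It is generated by a reflection. Hence $X^\flat\wedge dX^\flat=0$ on the principal orbits in each slice, and by density everywhere. It follows that $|\nabla X|=\sqrt2\,|\nabla\varphi|$ off the axis, and that $\nabla X$ has rank two on the axis. The action is effective, so $SO(2)$ rotates the normal plane of the axis with weight one. In particular $|\nabla X|=\sqrt2$ there.

We claim that
\begin{equation}\label{near}
\dist(x,\Z)\le CR(x)^{-1/2}\quad\text{whenever $R(x)$ is large.}
\end{equation}
Suppose instead that $R(x_i)\to\infty$ and $R(x_i)\dist^2(x_i,\Z)\to\infty$, where the distance may be infinite. Pass to a limit as in Theorem \ref{sing}(3).

A geodesic which starts orthogonally to $X$ stays orthogonal to $X$. Along it, $\varphi''=-\sec(\gamma',X)\varphi$. After rescaling, $\varphi$ is positive on ever larger balls, on which the curvature is locally uniformly bounded. So $|\nabla\varphi|/\varphi$ is locally uniformly bounded. Suitable multiples of $X$ therefore subconverge to a nowhere vanishing Killing field $Y$ with $Y^\flat\wedge dY^\flat=0$. Since $\sec\ge0$ in the limit, $|Y|$ is positive and concave along the complete geodesics orthogonal to $Y$. So $|Y|$ is constant and $Y$ is parallel.

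The limit is thus covered by a round cylinder, with $Y$ tangent to the line, and it has finite diameter modulo the flow of $Y$. For large $i$, the orbits through a ball of fixed rescaled radius about $x_i$ consequently form an open and closed subset of the slice. We have shown that $x_i$ lies in a compact component which misses the axis, and on which $R\ge R(x_i)/2$.

However, no compact component of a slice misses the axis. To see this, follow such a component backwards along worldlines, over a maximal interval with infimum $t_0$. The minimum of $R$ on it is non-decreasing in time, so it stays bounded as $t\downarrow t_0$. By the previous paragraph, the maximum of $R$ stays bounded as well. By Theorem \ref{sing}(2), the component extends to time $t_0$, and beyond it if $t_0>0$. So $t_0=0$ and the component is $N$. This is impossible, since $X$ commutes with $\partial_t$ and has zeros on $N$. This proves \eqref{near}.

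By Theorem \ref{sing}(2) and (3), the slices have uniformly bounded geometry at scale $r(y)=(1+R(y))^{-1/2}$. Integrating the equation $\nabla^2X=\Rm*X$ from the axis, we obtain from \eqref{near} that $\varphi\le Cr$ where $R$ is large. Hence the sets $\{\varphi\ge\delta\}$ are compact. The assertion about balls follows from (3) where $R$ is large, and from (2) elsewhere. Since $(\partial_t-\Delta)\varphi^2=-2|\nabla X|^2$, the maximum principle now gives $\varphi\le\ell$.

Finally, let $\varphi(y)$ be small. If $\varphi(y)/r(y)$ is below a fixed small constant, the orbit of $y$ lies in a convex ball, and its centre of mass is on the axis. Otherwise $R(y)$ is large, and \eqref{near} applies. In both cases $\dist(y,\Z)\le C\varphi(y)$. A shortest geodesic from $y$ to $\Z$ is orthogonal to $X$, so it lies in $U_t$ until it reaches $\Z$. On it $|\nabla X|\le C$, and so $\varphi\le C\varphi(y)$. Its $\hat g$-length is therefore at most $C\varphi(y)^2$.
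\end{proof}

\begin{lemm}\label{disc}
The function $A$ is finite, and continuous along worldlines. For $x\in U_t$, the number $A(x,t)$ is the least $\hat g$-length of a curve from $x$ to the axis. It is attained by a $\hat g$-geodesic $\gamma:[0,a]\to\M_t$, parametrised by $g$-arclength, which is smooth up to the axis and meets it orthogonally. In particular $(\varphi\circ\gamma)'(a)=-1$.
\end{lemm}

\begin{proof}
A compact component of $U_t$ would generate a compact component of $\M_t$ missing the axis. So by Lemma \ref{axis}, every component of $U_t$ contains points where $\varphi$ is arbitrarily small, and $A$ is finite. Every curve from $x$ to the axis has $\hat g$-length at least $A(x,t)$.

By the Hopf--Rinow argument, there is an inextendible $\hat g$-geodesic $\gamma$ from $x$ whose $\hat g$-length is $A(x,t)$. It leaves every compact subset of $U_t$, so $\varphi\to0$ along it. In terms of $g$-arclength, eventually
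\[
\frac{d}{ds}A(\gamma(s))=-\varphi\le-\sqrt{A/C}.
\]
So the $g$-length which remains after a point $y$ is at most $2C\varphi(y)$. By Lemma \ref{axis}, $\gamma$ converges in $\M_t$, necessarily to a point of the axis.

The orbit of $\gamma$ is a minimal surface of finite area, with metric $ds^2+\varphi^2d\theta^2$. Since $\int ds/\varphi=\infty$, it is conformally a punctured disc. Its conformal parametrisation extends smoothly over the puncture \cite{SU}. The leading Taylor term there is an equivariant homogeneous harmonic polynomial. The isotropy representation has weight one, so this term is linear. Hence the disc is immersed and orthogonal to the axis.

A compact ball and a compact curve both survive for nearby times, with almost the same metric. These two facts give the lower and the upper semicontinuity of $A$.
\end{proof}

Hamilton \cite{Ha99} computed the evolution of the area of a minimal disc under Ricci flow. For the use of the second variation to bound such rates from below, compare \cite{MN}. In our situation the same non-negative integrand appears in the evolution of the area and in its second variation.

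\begin{lemm}\label{area}
Let $D^+$ denote the upper right derivative in time.
\begin{itemize}
\item[(i)] Along every worldline in $\U$, $D^+A(x,t)\le-2+2|\nabla\varphi|(x,t)$.
\item[(ii)] If $x$ and $y$ are joined by a shortest $\hat g$-geodesic, then
\[
D^+\hat d_t(x,y)\le2|\nabla\varphi|(x,t)+2|\nabla\varphi|(y,t).
\]
\item[(iii)] Suppose that for $t\in[0,t_1]$ the ball $\bar B_t(p,\frac12)$ is compact, and that $|\Rm_G|\le K_1$ and $|\nabla u|\le1$ on it. Then
\[
A(p,t)\ge A(p,0)-2t-C(n,K_1)\,\ell t\quad\text{on }[0,t_1].
\]
\end{itemize}
\end{lemm}

\begin{proof}
Let $\gamma:[0,a]\to\M_t$ be a $\hat g$-geodesic with $g$-unit tangent $e$. It satisfies $\nabla_ee=\nabla^\perp u$, where $\perp$ denotes the part normal to $e$. So along $\gamma$,
\[
\varphi''=-\varphi H(e,e)+\varphi|\nabla^\perp u|^2 .
\]
Move $\gamma$ along worldlines. By \eqref{flow} and \eqref{W}, $\partial_t(\varphi\,ds)=-(W(e)+2H(e,e))\,\varphi\,ds$. Therefore
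\begin{equation}\label{first}
\frac d{dt}\int_\gamma\varphi\,ds=2\varphi'(a)-2\varphi'(0)-\int_0^aE\varphi\,ds,
\end{equation}
where $E=W(e)+2|\nabla^\perp u|^2\ge0$. This proves (ii). For the curve of Lemma \ref{disc} we have $\varphi'(a)=-1$, and its endpoint stays on the axis. This proves (i).

For (iii), take the curve of Lemma \ref{disc} which starts at $p$. Let $e_1,\dots,e_{n-1}$ be an orthonormal frame of its normal bundle in $U_t$, parallel for the normal connection. At $s=a$ these vectors are tangent to the axis, which is totally geodesic. So for any function $f$ with $f(0)=0$, exponentiating $fe_i$ gives a variation through curves from $p$ to the axis. The second variation of $\int\varphi\,ds$ is
\[
\int_0^a\Big(f'^2-f^2\big(\Rm_g(e,e_i)+H(e_i,e_i)+2\,du(e_i)^2\big)\Big)\varphi\,ds\ \ge0 .
\]
Summing over $i$, we get
\[
\int_0^af^2E\varphi\,ds\le(n-1)\int_0^af'^2\varphi\,ds .
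\]
Take $f=\min(2s,1)$. We have $\varphi\le\ell$ everywhere, and $E\le C(n,K_1)$ for $s\le\frac12$. Hence $\int_0^aE\varphi\,ds\le C\ell$. Also $|\varphi'(0)|\le\ell$. Using $\gamma$ as a competitor at earlier times, we obtain from \eqref{first}
\[
A(p,t-h)\le A(p,t)+(2+C\ell)h+o(h).
\]
As $A(p,\cdot)$ is continuous, (iii) follows.
\end{proof}

\section{Local results for warped product flows, and a bound of the form $\frac ct$}

In this section $G=g+e^{2u}d\theta^2$ is a weakly PIC Ricci flow on a spacetime $\U\times\R$. The worldline of $p$ exists on $[0,t_1]$, where $t_1\le1$. We use Perelman's distance estimates \cite[Lemma 8.3]{Pe}. If $|\Rm_G|\le r^{-2}$ on the ball of radius $r$ about a point, then the distance $d$ from that point satisfies $(\partial_t-\Delta_G)d\ge-C(n)/r$ outside the ball, in the barrier sense. If the bound holds on the balls about two points, their distance decreases at rate at most $C(n)/r$. Shortest geodesics of $U_t$ are also shortest in $U_t\times\R$.

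The next lemma combines a computation of List \cite{List} with the localisation used in \cite{Ch}.

\begin{lemm}\label{grad}
Suppose that the balls $B_t(p,D)$ are relatively compact, that $|\Rm_G|\le K_1$ on $B_t(p,\frac12)$, and that $u(\cdot,0)$ is constant on $B_0(p,D)$. If $D\ge D_0(n,K_1)$, then $|\nabla u|\le C/D$ on $B_t(p,D/2)$, with a universal constant $C$.
\end{lemm}

\begin{proof}
Put $P=|\nabla u|^2$. The function $u$ solves the heat equation of $G$, and $\nabla_G^2u(\tau,\tau)=P$. Hence
\[
(\partial_t-\Delta_G)P=-2|\nabla^2_Gu|^2\le-2P^2 .
\]
Let $d$ be the $G(t)$-distance from $(p,0)$. There is $C_1(n,K_1)$ such that $(\partial_t-\Delta_G)(d+C_1t)\ge0$ where $d\ge\frac12$. Let $\chi$ be smooth and non-increasing, equal to $1$ on $[0,\frac23]$ and to $0$ on $[\frac56,\infty)$. Then $\eta=\chi^2((d+C_1t)/D)$ has compact support, and
\[
(\partial_t-\Delta_G)\eta\le CD^{-2},\qquad|\nabla\eta|^2\le CD^{-2}\eta .
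\]
The function $\eta P$ vanishes at $t=0$. At a positive maximum we find, using Calabi's trick if necessary, that $0\le-2\eta P^2+CD^{-2}P$. So $\eta P\le CD^{-2}$.
\end{proof}

The last lemma follows the pattern of the local curvature estimates in \cite{ST,BCW,La1}. Those rely on a lower Ricci bound, which $g$ need not have. Its place is taken by a Bakry--\'Emery bound for $\hat g$.

\begin{lemm}\label{curv}
Let $\rho\ge1$ and $v>0$. Suppose that for all $t\in[0,t_1]$ the ball $B_t(p,20\rho)$ is relatively compact, that $|\nabla u|\le(50\rho)^{-1}$ on it, and that $\vol B_t(p,\frac12)\ge v$. Then
\[
|\Rm_G|\le C(n,v,\rho)/t\quad\text{on }B_t(p,\rho).
\]
\end{lemm}

\begin{proof}
We first show that there is $v'=v'(n,v,\rho)>0$ with
\begin{equation}\label{vol}
\vol B_t(x,r)\ge v'r^n\quad\text{for }x\in B_t(p,2\rho),\ r\le1 .
\end{equation}
Fix $t$, and add a constant to $u$ so that $u(p,t)=0$. Then $\frac23\le e^u\le\frac32$ on $B_t(p,20\rho)$. Inequality \eqref{W} says that
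\[
\Ric_g\ge(\Delta u+|\nabla u|^2)g-\nabla^2u-du\otimes du .
\]
For $\hat g=e^{2u}g$ we have
\begin{align*}
\Ric_{\hat g}&=\Ric_g-(n-2)(\nabla^2u-du\otimes du)-(\Delta u+(n-2)|\nabla u|^2)g,\\
\hat\nabla^2u&=\nabla^2u-2\,du\otimes du+|\nabla u|^2g .
\end{align*}
Consequently
\[
\Ric_{\hat g}+(n-1)\hat\nabla^2u\ge2|\nabla u|^2g-(n+1)\,du\otimes du\ge-(n-1)\hat g .
\]
The weight $(n-1)u$ and its gradient are bounded. So the weighted Bishop--Gromov inequality \cite[Theorem 1.2]{WW} applies to the $\hat g$-ball of radius $5\rho$ about $x$, with constants depending only on $n$ and $\rho$. This ball contains $B_t(p,\frac12)$ and lies in $B_t(p,10\rho)$. This proves \eqref{vol}.

Now suppose that the lemma fails along a sequence of flows. For each of them, let $(\bar x,\bar t)$ maximise
\[
t\,(2\rho-d_t(p,x))_+^2\,|\Rm_G|(x,t).
\]
Put $Q=|\Rm_G|(\bar x,\bar t)$ and $s=2\rho-d_{\bar t}(p,\bar x)$. The maxima tend to infinity, so $Q\bar t\to\infty$ and $Qs^2\to\infty$. Moreover
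\[
|\Rm_G|\le8Q\quad\text{on }B_t(p,2\rho-s/2),\quad t\in[\bar t/2,\bar t\,].
\]
As long as a worldline is at distance at most $2\rho-3s/4$ from $p$, this distance grows backwards in time at rate at most $C\sqrt Q$. So for each $L$, the worldlines of $B_{\bar t}(\bar x,LQ^{-1/2})$ eventually exist on $[\bar t-L/Q,\bar t\,]$ and stay in that region.

Rescale $G$ by $Q$ about $(\bar x,0)$ and time $\bar t$. By \eqref{vol} and Hamilton's compactness theorem, a subsequence converges to a complete ancient flow of bounded curvature. It is non-flat and weakly PIC, and it has Euclidean volume growth at its final time. After rescaling, $|\nabla u|\le Q^{-1/2}\to0$. So the normalised fields $\partial_\theta$ converge to a vector field which is parallel at all times. The universal cover of the limit is thus the product of $\R$ with an $n$-dimensional ancient flow. This factor is non-flat, has Euclidean volume growth, and is weakly PIC1 by \eqref{Z}. This contradicts Theorem \ref{ancient}.
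\end{proof}

This completes the proofs of the lemmas used for Theorem \ref{main}.

\begin{rema}
Hypothesis (b) was used only to obtain $\ell\ge1/(20\sqrt K\,c)$ in Lemma \ref{cap}. The axis absorbs area at the rate $4\pi$, like the tip of a cigar soliton, so it travels at a speed of about $2/\ell$. It must not cover the distance $c$ before time $T$. This is the origin of the quadratic rate in (b), and of the value of $T$.
\end{rema}

\end{document}
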